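# A Resolvent Calculus with Entrywise Operations and the Exact Asymptotics of the Graphical Lasso

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting behaviour of the graphical lasso when dimension and sample size are proportional and the edges of the graph are random, with strengths at the noise level. The entries of the estimator are distributed like soft-thresholded Gaussian observations. Its spectrum is that of an explicit function of a deformed sample covariance matrix, and four scalar equations couple the two descriptions. The result holds for every aspect ratio and every penalty level, with no added ridge term, for symmetric innovations with four moments. The main tool is a calculus that follows a sample covariance matrix through any finite sequence of spectral and entrywise operations. Applications include the exact Kullback–Leibler loss, the error rates of edge selection, a debiased estimator, and a closed-form generalized cross-validation criterion.

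MSC2020 subject classifications: Primary 60B20; Secondary 62H22, 62H12, 46L54.

Keywords and phrases: Deterministic equivalents; graphical lasso; precision-matrix estimation; free probability; generalized cross-validation.

## 1 Introduction

Deterministic equivalents reduce the risk of a high-dimensional estimator to a few scalar equations, provided that the estimator is built from resolvents. Let $x_1,\dots,x_n\in\mathbb R^p$ have covariance $\Sigma_n$, and put $\hat\Sigma_n=n^{-1}\sum_kx_kx_k^\top$. Stark and Dörnemann (2026) give a quantitative calculus for the resolvents of $\hat\Sigma_n$. They apply it to the estimation of $\Omega_n=\Sigma_n^{-1}$ by a multiple of a resolvent, and obtain the loss of this estimator and an observable tuning criterion.

The standard estimator of a sparse precision matrix is the graphical lasso (Yuan and Lin, 2007; Friedman et al., 2008),
$$\hat\Omega_n=\operatorname*{arg\,min}_{\Omega\succ0}\Big\{\operatorname{tr}(\hat\Sigma_n\Omega)-\log\det\Omega+\frac{\lambda}{\sqrt p}\sum_{i\ne j}|\Omega_{ij}|\Big\}.\tag{1.1}$$
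It is characterized by
$$\hat\Omega_n^{-1}=\hat\Sigma_n+\hat U_n,\qquad (\hat U_n)_{ii}=0,\qquad \sqrt p\,(\hat U_n)_{ij}\in\lambda\,\partial|\cdot|\big((\hat\Omega_n)_{ij}\big)\quad(i\neq j).\tag{1.2}$$
The first condition is spectral and the last is entrywise. No basis simplifies both, and resolvent methods alone do not apply.

**Main contributions.**

- We find the limiting entries and spectrum of (1.1) in the proportional regime (Section 2).
- We extend the resolvent calculus to entrywise operations (Section 3). Each matrix receives a limit that is at once an operator and a scalar random variable.
- We derive exact losses and selection error rates, a data-driven debiasing step, and a consistent tuning criterion that needs no refitting (Section 4).
- We prove a splitting lemma for small residuals (Section 5). It lets us treat (1.1) itself, although this problem is not uniformly strongly convex.

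| Quantity | Limit | Result |
|---|---|---|
| entries of $\sqrt p\,\hat\Omega_n$ | soft thresholding of $\alpha\Theta+\sigma\xi$ | Thm. 2.1(a) |
| spectrum of $\hat\Omega_n$ | law of $\phi_\beta(\mathbf M)$ | Thm. 2.1(b) |
| entries of the debiased estimator | $\alpha\Theta+\sigma\xi$ | Prop. 4.2 |
| GCV minus test loss | $0$ | Prop. 4.3 |

*Table 1: Summary of the results for the graphical lasso. The symbols are defined in Section 2.*

### 1.1 Related work

Deterministic equivalents for resolvents include those of Hachem et al. (2007) and the local laws of Knowles and Yin (2017), Fan et al. (2026) and Ma and Misiakiewicz (2026). These concern spectral functions of $\hat\Sigma_n$. The spectrum after one entrywise operation was found by Cheng and Singer (2013), and the operator norm by Fan and Montanari (2019). The solution of (1.2) requires unboundedly many operations of both kinds.

The theory of the graphical lasso gives rates and support recovery (Rothman et al., 2008; Ravikumar et al., 2011) and debiasing (Janková and van de Geer, 2015), for degrees much smaller than $\sqrt n$. Exact asymptotics are known for the lasso in regression (Bayati and Montanari, 2012; Celentano et al., 2023), and are being extended to other non-Gaussian risk minimization problems (Wen et al., 2025; Yaakoubi et al., 2026). There the number of parameters is of order $n$, whereas (1.1) has order $n^2$ parameters. We know of no earlier exact description of (1.1) for $p\asymp n$.

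Several ingredients are borrowed.

- The matrices (3.1) are graph matrices (Ahn et al., 2016). Related expansions are used by Male (2020) and Jones and Pesenti (2024).
- The equations (2.3) resemble those of vector approximate message passing (Rangan et al., 2019).
- The program (B.1) is modelled on Gordon's auxiliary problem (Thrampoulidis et al., 2015).
- The iteration in Lemma 5.1 is modelled on that of Lyubarskii and Vershynin (2010).

Our edge model is the analogue of the independent prior with linear sparsity used for the lasso. Deterministic graphs with strong edges are not covered. Unlike Stark and Dörnemann (2026), we obtain no rates of convergence.

Sections 2 to 5 state the results, and the appendix contains the proofs.

**Notation and terminology.** The operator, Frobenius and trace norms of a matrix are $\|B\|_2$, $\|B\|_F$ and $\|B\|_1$, and $|B|_1=\sum_{i\ne j}|B_{ij}|$. The norm of an $L^2$ space is $\|\cdot\|$. Soft thresholding is $\operatorname{st}(x;b)=\operatorname{sign}(x)(|x|-b)_+$. Bold capitals denote elements of a von Neumann algebra with a faithful normal tracial state $\tau$. Limits of random quantities are in probability as $n\to\infty$.

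## 2 Deterministic Equivalents for the Graphical Lasso

Let $X_n=(x_1,\dots,x_n)^\top$, and let $g$ and $g_{ij}=g_{ji}$, $i<j$, be independent standard normal variables.

**Assumption 2.1.**

(A-1) $\gamma_n=p/n\to\gamma\in(0,\infty)$.

(A-2) $X_n=Z_n\Sigma_n^{1/2}$. The entries of $Z_n$ are i.i.d., independent of $(g_{ij})$, with a fixed symmetric law of variance one and finite fourth moment.

(A-3) $\Sigma_n^{-1}=\Omega_n=I+A_n$, where $(A_n)_{ii}=0$ and $(A_n)_{ij}=\vartheta(g_{ij})/\sqrt p$. The function $\vartheta$ is odd, bounded and Lipschitz, and $\Theta=\vartheta(g)$ satisfies $s^2:=\mathbb E\Theta^2<1/4$.

For example, $\Theta$ may vanish with a given probability and otherwise be uniform on a symmetric interval. The case $\Theta=0$ gives $\Sigma_n=I$.

Fix $\bar s\in(2s,1)$. With probability tending to one, $\|A_n\|_2\le\bar s$. On the complementary event we define $\Sigma_n$ by first clipping the eigenvalues of $A_n$ to $[-\bar s,\bar s]$. The minimizer (1.1) exists and is unique when $\hat\Sigma_n$ has positive diagonal (Ravikumar et al., 2011, Lemma 3), which also holds with probability tending to one.

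The limit has an entrywise half and a spectral half. Both depend on parameters $\alpha,d\in\mathbb R$ and $\sigma,\kappa>0$. For the first half, let $\xi$ be standard normal and independent of $\Theta$, and set
$$h=\alpha\Theta+\sigma\xi,\quad \omega=\operatorname{st}(h;\kappa\lambda),\quad u=\frac{h-\omega}{\kappa},\quad c=\mathbb P(\omega\ne0),\quad\beta=\frac{1-c}{c\kappa}.\tag{2.1}$$
Gaussian integration by parts gives $\mathbb E\omega\xi=c\sigma$. Write $\omega=t\Theta+c\sigma\xi+\omega_\perp$ with $\omega_\perp$ orthogonal to $\Theta$ and $\xi$, and put $y=\|\omega_\perp\|>0$. If $s=0$, we set $\alpha=t=0$.

For the second half, let $\mathbf A,\mathbf W,\mathbf P$ be free. The first two are semicircular with variances $s^2$ and $1$, and $\mathbf P$ has the Marchenko–Pastur law with ratio $\gamma$ and mean one. Put $\mathbf\Sigma=(1+\mathbf A)^{-1}$, $\mathbf S=\mathbf\Sigma^{1/2}\mathbf P\mathbf\Sigma^{1/2}$, and
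$$\mathbf M=\mathbf S-\beta d-\frac{(t-c\alpha)\mathbf A+y\mathbf W}{c\kappa},\qquad \mathbf\Omega=\phi_\beta(\mathbf M),\qquad \phi_\beta(x)=\frac{\sqrt{x^2+4\beta}-x}{2\beta}.\tag{2.2}$$
Thus $\mathbf\Omega$ is the positive solution of $\mathbf\Omega^{-1}-\beta\mathbf\Omega=\mathbf M$. It is bounded and has a bounded inverse. The two halves are coupled by
$$\tau(\mathbf\Omega)=d,\qquad\tau(\mathbf\Omega\mathbf A)=\mathbb E\omega\Theta,\qquad\tau(\mathbf\Omega\mathbf W)=y,\qquad\tau(\mathbf\Omega^2)=d^2+\mathbb E\omega^2.\tag{2.3}$$

**Theorem 2.1.** *Under Assumption 2.1, for every $\lambda>0$, the system (2.3) has exactly one solution $(\alpha,\sigma,\kappa,d)$. For this solution the following hold.*

*(a) For every Lipschitz $\varphi:\mathbb R^3\to\mathbb R$,*
$$\frac1{p^2}\sum_{i\ne j}\varphi\big(\sqrt p\,(\Omega_n)_{ij},\sqrt p\,(\hat\Omega_n)_{ij},\sqrt p\,(\hat U_n)_{ij}\big)\longrightarrow\mathbb E\varphi(\Theta,\omega,u).$$

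*(b) Let $(B_n,\mathbf B)$ be $(I,1)$, $(\Sigma_n,\mathbf\Sigma)$ or $(\hat\Sigma_n,\mathbf S)$. If $f$ is the identity, or is bounded and continuous on $(0,\infty)$, then*
$$p^{-1}\operatorname{tr}[B_nf(\hat\Omega_n)]\longrightarrow\tau[\mathbf Bf(\mathbf\Omega)].$$
*Moreover, $p^{-1}\log\det\hat\Omega_n\to\tau(\log\mathbf\Omega)$.*

**Proof outline for Theorem 2.1.** Section 3 constructs a Hilbert space in which both conditions in (1.2) make sense. A convex program yields a solution of (2.3), and a contraction lifts it to a solution of (1.2) in that space. The calculus converts this into matrices that satisfy (1.2) up to a residual of Frobenius norm $o(\sqrt p)$. The lemmas of Section 5 show that $\hat\Omega_n$ is close to these matrices. The details are in Appendix B.

**Remark 2.1.** On the spectral side, the $\ell_1$ penalty acts as a ridge penalty of strength $\beta$, a shift along $\mathbf A$, and an additional Wigner noise. The operator $\mathbf M$ is the limit of a sample covariance matrix plus a function of $\Sigma_n$ plus an independent Wigner matrix. Hence (2.3) can be evaluated with the usual resolvent equations.

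## 3 Deterministic Equivalents for Spectral and Entrywise Expressions

In this section we assume only (A-1), and that the entries of $Z_n$ are independent, independent of $(g_{ij})$, centered, of variance one and with uniformly bounded fourth moments.

A *network* is a finite multigraph with an ordered pair of terminals, built from two elementary networks. These are the edge $\mathsf e$ and the path $\mathsf c$ of length two. The midpoint of $\mathsf c$ is a *sample vertex*, and all other vertices are *variable vertices*. There are two ways to combine networks:

- The series composition $F\cdot G$ glues the second terminal of $F$ to the first terminal of $G$.
- The parallel composition $F\parallel G$ glues both pairs of terminals.

Every network is of exactly one type: $\mathsf e$, $\mathsf c$, series or parallel. We write $F^\top$ for $F$ with its terminals exchanged.

Let $F$ have $v$ inner variable vertices and $v'$ sample vertices. Define the $p\times p$ matrix $M_F$ with zero diagonal by
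$$(M_F)_{ij}=p^{-(v+1)/2}n^{-v'/2}\sum_{\pi}\prod_{\{a,b\}}\mathrm{He}_{m_{ab}}(g_{\pi(a)\pi(b)})\prod_{\{k,a\}}Z_{\pi(k)\pi(a)}.\tag{3.1}$$
Here $\pi$ labels the variable vertices injectively by $\{1,\dots,p\}$, with the terminals labelled $i,j$, and the sample vertices injectively by $\{1,\dots,n\}$. The first product runs over pairs of variable vertices, $m_{ab}$ is their edge multiplicity, and $\mathrm{He}_m$ is the monic Hermite polynomial. The second product runs over the edges at sample vertices.

Let $\langle F,G\rangle$ be the number of isomorphisms $F\to G$, acting on vertices and edges and preserving terminals and vertex types. Let $\mathcal H$ be the complex Hilbert space spanned by the networks with this inner product. Adjoin orthonormal vectors $\mathbf 1,\mathbf j\perp\mathcal H$, with $M_{\mathbf 1}=I$ and $M_{\mathbf j}$ the matrix with zero diagonal and all other entries $p^{-1/2}$. Orthogonality of the Hermite polynomials gives
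$$p^{-1}\mathbb E\operatorname{tr}(M_a^*M_b)\to\langle a,b\rangle$$
for finite linear combinations $a,b$. Call $a$ *Hermitian* if $\bar a^\top=a$. The space $\mathcal H$ has two interpretations.

*As operators.* Let $\mathcal H_1$ be the closed span of the non-series networks. Each network factors uniquely in series into such networks, and $\langle\cdot,\cdot\rangle$ is multiplicative over the factors. So $\mathbb C\mathbf 1\oplus\mathcal H$ is the full Fock space over $\mathcal H_1$. With $\ell(\eta)b=\eta\cdot b$, put, for Hermitian $\eta\in\mathcal H_1$,
$$L_\eta=\ell(\eta)+\ell(\eta)^*+\sqrt\gamma\,\langle\mathsf c,\eta\rangle\,\ell(\mathsf c)\ell(\mathsf c)^*.$$
With respect to $\tau(\cdot)=\langle\mathbf 1,\cdot\,\mathbf 1\rangle$, the $L_\eta$ with $\eta\perp\mathsf c$ form a semicircular family. This family is free from $\mathbf P=1+\sqrt\gamma L_{\mathsf c}$, which has the Marchenko–Pastur law (Nica and Speicher, 2006, Lectures 7 and 13). If $\mathcal M$ is the von Neumann algebra generated by the $L_\eta$, then $\mathbf X\mapsto\mathbf X\mathbf 1$ identifies $L^2(\mathcal M,\tau)$ with $\mathbb C\mathbf 1\oplus\mathcal H$.

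*As random variables.* Let $\mathcal H_2$ be the closed span of the non-parallel networks. Each network factors in parallel into such networks, uniquely up to order. So $\mathbb C\mathbf j\oplus\mathcal H$ is the symmetric Fock space over $\mathcal H_2$, that is, the $L^2$ space of a Gaussian process (Janson, 1997, Chapter 4). The vector $\mathbf j$ is the constant $1$, the real elements of $\mathcal H_2$ are jointly Gaussian, and $\parallel$ is the Wick product.

For a sequence of random matrices, put $[\![B_n]\!]^2=\limsup_np^{-1}\mathbb E\|B_n\|_F^2$. We say that $B_n$ has *symbol* $b$, and write $B_n\rightsquigarrow b$, if
$$\inf_{b'}\big\{\|b-b'\|+[\![B_n-M_{b'}]\!]\big\}=0,$$
where $b'$ ranges over finite combinations. This relation is linear, is preserved under limits in the two norms, and implies $[\![B_n]\!]=\|b\|$. By a diagonal argument, every real Hermitian $b\in\mathcal H$ is the symbol of a sequence of real symmetric matrices with zero diagonal.

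**Theorem 3.1.**

*(a) $Z_n^\top Z_n/n\rightsquigarrow\mathbf P$.*

*(b) Let $B_n\rightsquigarrow b\in L^2(\mathcal M)$. Then $p^{-1}\operatorname{tr}B_n\to\tau(b)$ in $L^2$. If $B_n$ is Hermitian and $f:\mathbb R\to\mathbb R$ is Lipschitz, then $f(B_n)\rightsquigarrow f(b)$.*

*(c) If $Y_n\rightsquigarrow\mathbf Y\in\mathcal M$, $\|Y_n\|_2\le C$ and $B_n\rightsquigarrow b\in L^2(\mathcal M)$, then $Y_nB_n\rightsquigarrow\mathbf Yb$.*

*(d) Let $B_n^l\rightsquigarrow b_l\in\mathcal H$, $l\le k$, be real, and let $\varphi:\mathbb R^k\to\mathbb R$ be Lipschitz. The matrix with zero diagonal and entries $p^{-1/2}\varphi(\sqrt p\,(B_n^1)_{ij},\dots,\sqrt p\,(B_n^k)_{ij})$ has as symbol the random variable $\varphi(b_1,\dots,b_k)$. The average of these values of $\varphi$ over $i\ne j$ converges in $L^2$ to $\mathbb E\varphi(b_1,\dots,b_k)$.*

If the expectation in (d) vanishes, the new symbol lies in $\mathcal H$, and (b) and (c) apply to it again. Spectral and entrywise operations can therefore be alternated any fixed number of times. The proof is in Appendix C.

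## 4 Applications

Throughout, Assumption 2.1 holds and the parameters are those of Theorem 2.1. Proofs are in Appendix D.

### 4.1 Loss and edge selection

Let $\hat c$ be the fraction of nonzero off-diagonal entries of $\hat\Omega_n$.

**Proposition 4.1.** *We have $\hat c\to c$ and*
$$p^{-1}\{\operatorname{tr}(\Sigma_n\hat\Omega_n)-\log\det(\Sigma_n\hat\Omega_n)-p\}\to\tau(\mathbf\Sigma\mathbf\Omega)-\tau(\log\mathbf\Sigma)-\tau(\log\mathbf\Omega)-1.$$
*The fraction of absent edges that are selected tends to $\mathbb P(\sigma|\xi|>\kappa\lambda)$, if $\mathbb P(\Theta=0)>0$. The fraction of present edges that are selected tends to $\mathbb P(|h|>\kappa\lambda\mid\Theta\ne0)$, if $s>0$.*

### 4.2 Debiasing

Let $o_1,\dots,o_p$ be the eigenvalues of $\hat\Omega_n$, with orthonormal eigenvectors $q_1,\dots,q_p$. When $0<\hat c<1$, define $\hat\beta>0$ and $\hat\kappa$ by
$$\frac1{p^2}\sum_{k,l}\frac1{1+\hat\beta o_ko_l}=\hat c,\qquad\hat\kappa=\frac{1-\hat c}{\hat c\hat\beta}.\tag{4.1}$$

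**Proposition 4.2.** *We have $\hat\beta\to\beta$ and $\hat\kappa\to\kappa$. Let $\hat H_n=\hat\Omega_n+\hat\kappa(\hat\Omega_n^{-1}-\hat\Sigma_n)$. The empirical law of $\sqrt p\,((\Omega_n)_{ij},(\hat H_n)_{ij})$, $i\neq j$, converges weakly in probability to that of $(\Theta,\alpha\Theta+\sigma\xi)$.*

### 4.3 Generalized cross-validation for the graphical lasso

The test loss is $\mathcal L_n(\lambda)=p^{-1}\{\operatorname{tr}(\Sigma_n\hat\Omega_n)-\log\det\hat\Omega_n\}$. Let $D=\operatorname{diag}(o_k^{-1}-\hat\beta o_k)$, let $r\in\mathbb R^p$ have entries $r_k=(q_k^\top\hat\Sigma_nq_k/n)^{1/2}$, and define
$$\operatorname{GCV}_n(\lambda)=\frac np\,r^\top\phi_{\hat\beta}(D-rr^\top)\,r-\frac1p\log\det\hat\Omega_n.$$

**Proposition 4.3.** *For every $\lambda>0$, $\operatorname{GCV}_n(\lambda)-\mathcal L_n(\lambda)\to0$. Consequently, a minimizer of $\operatorname{GCV}_n$ over a fixed finite set of penalties has excess test loss $o_{\mathbb P}(1)$ relative to the best penalty in that set.*

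## 5 Splitting of small residuals

The calculus controls residuals in Frobenius norm. For $\hat\Omega_n$, however, the objective controls only the trace and $|\hat\Omega_n|_1$. The next two lemmas bridge this gap, and are proved in Appendix E.

Call a sequence of real symmetric random matrices *regular* if it has the following two properties.

- Each matrix is an $L/\sqrt p$-Lipschitz function, in Frobenius norm, of a standard Gaussian vector, with $L$ independent of $n$.
- Its law is invariant under conjugation by signed permutation matrices.

**Lemma 5.1.** *If $R_n$ is regular and $[\![R_n]\!]=0$, then $R_n=R_n^{(1)}+R_n^{(2)}$ with $\|R_n^{(1)}\|_2\to0$ and $\sqrt p\max_{i,j}|(R^{(2)}_n)_{ij}|\to0$.*

**Lemma 5.2.** *Let $Y_n$ be regular and $\varphi$ Lipschitz. Put $w_{ij}=\varphi(\sqrt p\,(Y_n)_{ij})$ and $\bar w=\mathbb Ew_{12}$. Then, uniformly over real symmetric $\Delta$,*
$$\bar w\,|\Delta|_1\le\sum_{i\ne j}w_{ij}|\Delta_{ij}|+O_{\mathbb P}(\sqrt p)\,\|\Delta\|_1.$$

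# Appendix

## A Preliminaries and notations

Constants $C$ do not depend on $n$, and we often drop the index $n$. We use the following standard facts.

**(F1)** If $f$ is $L$-Lipschitz, then $B\mapsto f(B)$ is $L$-Lipschitz on Hermitian matrices in Frobenius norm, and on self-adjoint elements of $L^2(\tau)$.

**(F2)** On the positive cone of $L^2(\tau)$, the map $O\mapsto-\tau(\log O)$ is lower semicontinuous and strictly convex. It has a subgradient at $O$ exactly when $O^{-1}\in L^2(\tau)$, namely $-O^{-1}$.

**(F3)** We have $\|A_n\|_2\to2s$. An $n\times p$ matrix with centered i.i.d. entries from a fixed law with variance $\rho^2$ and finite fourth moment has norm $(\rho(1+\sqrt\gamma)+o_{\mathbb P}(1))\sqrt n$ (Bai and Silverstein, 2010, Chapter 5).

**(F4)** An $L$-Lipschitz real function of a standard Gaussian vector exceeds its mean by $x$ with probability at most $e^{-x^2/2L^2}$. If $V$ is a centered $L$-Lipschitz vector-valued function of such a vector, then $\mathbb E\sup_{a\in T}\langle V,a\rangle\le CL\,\mathbb E\sup_{a\in T}\langle G,a\rangle$ for every bounded $T$, where $G$ is standard Gaussian. This is Talagrand's comparison inequality (Vershynin, 2018, Corollary 8.6.3).

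## B Proofs of the results in Section 2

### B.1 Existence of a solution

**Lemma B.1.** *The system (2.3) has a solution.*

*Proof.* For $O\ge0$ in $L^2(\mathbf A,\mathbf P,\mathbf W)$ and real $\omega\in L^2(\Theta,\xi)$, write the orthogonal decompositions
$$O=d+t\mathbf A+y\mathbf W+O_\perp,\qquad\omega=t'\Theta+x\xi+\omega_\perp,$$
with $t=t'=0$ if $s=0$. Consider the convex program
$$\min\ \tau(\mathbf SO)-\tau(\log O)+\lambda\mathbb E|\omega|\quad\text{subject to}\quad t=t',\quad\|O_\perp\|\le x,\quad\|\omega_\perp\|\le y.\tag{B.1}$$

*Step 1: a minimizer exists.* Since $O\ge0$, and $\mathbf A,\mathbf W$ have operator norms $2s$ and $2$, we have $s|t|\le2d$ and $y\le2d$. A feasible pair therefore has $\|\omega\|\le4d+x$.

Let $\delta_T=\|(|\xi|-T)_+\|$. Then $x=\mathbb E\omega\xi\le T\mathbb E|\omega|+\delta_T(4d+x)$. If $\delta_T\le1/2$, this gives
$$x\le2T\mathbb E|\omega|+8\delta_Td.$$
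By freeness, $\mathbf S-\mathbf\Sigma$ is nonzero and orthogonal to $L^2(\mathbf A,\mathbf W)$. As $\mathbf\Sigma\ge1/2$, we get $\tau(\mathbf SO)\ge d/2-Cx$. Taking $T$ large yields $d\le C\{\tau(\mathbf SO)+\mathbb E|\omega|\}$.

Also $\tau(\mathbf SO)\ge0$ and $-\tau(\log O)\ge-\log d$. So $d$ and $\mathbb E|\omega|$ are bounded on sublevel sets, and then so are $\|O\|$ and $\|\omega\|$. Weak compactness gives a minimizer $(O,\omega)$.

*Step 2: multipliers.* The pair $(1+\mathbf W/4,\xi)$ satisfies both inequalities strictly, and $t'$ is unrestricted when $s>0$. Hence there are multipliers $a\in\mathbb R$ and $v,\nu\ge0$, satisfying complementary slackness, such that
$$O\ \text{ minimizes }\ \tau(\mathbf SO)-\tau(\log O)+a\tau(O\mathbf A)+v\|O_\perp\|-\nu\tau(O\mathbf W),$$
$$\omega\ \text{ minimizes }\ \lambda\mathbb E|\omega|-a\mathbb E\omega\Theta-v\mathbb E\omega\xi+\nu\|\omega_\perp\|.$$
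We take $a=0$ if $s=0$. By (F2),
$$O^{-1}-\mathbf S=a\mathbf A+ve-\nu\mathbf W,\qquad u:=a\Theta+v\xi-\nu e'\in\lambda\,\partial|\cdot|(\omega).\tag{B.2}$$
Here $e$ is a subgradient of $\|O_\perp\|$, orthogonal to $1,\mathbf A,\mathbf W$. Likewise $e'$ is a subgradient of $\|\omega_\perp\|$.

*Step 3: $v,\nu,y>0$.* Suppose that $v=0$. By (B.2), $O^{-1}\notin L^2(\mathbf A,\mathbf W)$, so $O_\perp\ne0$ and $x>0$. Let $\bar\omega=\mathbb E[\omega\mid\Theta]$. Passing from $\omega$ to $\bar\omega$ increases neither $\mathbb E|\omega|$ nor $\|\omega_\perp\|$, so minimality gives $\mathbb E|\omega|=\mathbb E|\bar\omega|$.

If $\nu>0$, minimality also shows that $\omega_\perp$ is a function of $\Theta$. If $\nu=0$, then $O\in L^2(\mathbf A,\mathbf P)$ by (B.2), so $y=0$ and $\omega_\perp=0$. In both cases $\omega=\bar\omega+x\xi$. Then $\mathbb E|\omega|>\mathbb E|\bar\omega|$, a contradiction. Thus $v>0$. Since $u$ is bounded, also $\nu>0$.

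If $y=0$, the automorphism $\mathbf W\mapsto-\mathbf W$ maps $O$ to another minimizer of its Lagrangian. By strict convexity it fixes $O$. Pairing (B.2) with $\mathbf W$ then gives $\nu=0$, which is false. Thus $y>0$.

*Step 4: the equations.* Slackness gives $\|O_\perp\|=x$ and $\|\omega_\perp\|=y$, so $e'=\omega_\perp/y$. Put $\kappa=y/\nu$, $\alpha=t+\kappa a$ and $\sigma=x+\kappa v>0$. Then $\omega+\kappa u=\alpha\Theta+\sigma\xi$, so $\omega$ and $u$ are as in (2.1).

Hence $x=c\sigma>0$, $v=\beta x$ and $e=O_\perp/x$. The first identity in (B.2) becomes $O^{-1}-\beta O=\mathbf M$, so $O=\mathbf\Omega$. The decompositions of $O$ and $\omega$ now give (2.3). ∎

### B.2 Lifting the solution to $\mathcal H$

Fix any solution of (2.3). Let $\theta=\vartheta(\mathsf e)$, computed as a random variable. It lies in the closed span of the networks $\mathsf e\parallel\dots\parallel\mathsf e$, so $\theta\in\mathcal H_1$ and $\theta\perp\mathsf c$. From now on we take $\mathbf A=L_\theta$, so that $\mathbf\Sigma,\mathbf S\in\mathcal M$.

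**Lemma B.2.** *There are real Hermitian $\omega^*,u^*\in\mathcal H$ with the following properties.*

*(i) As random variables, $(\theta,\omega^*,u^*)$ has the law of $(\Theta,\omega,u)$.*

*(ii) As operators, $(d+\omega^*,\mathbf\Sigma,\mathbf S)$ has the joint distribution of $(\mathbf\Omega,\mathbf\Sigma,\mathbf S)$, and $(d+\omega^*)^{-1}=\mathbf S+u^*$.*

*Proof.* Put $x=c\sigma$, $a=(\alpha-t)/\kappa$, $v=\beta x$ and $\nu=y/\kappa$. Then $x,y,v,\nu>0$, and (2.1)–(2.3) give
$$\begin{aligned}\omega&=t\Theta+x\xi+y\Phi,& u&=a\Theta+v\xi-\nu\Phi,\\ \mathbf\Omega-d&=t\mathbf A+x\Psi+y\mathbf W,&\mathbf\Omega^{-1}-\mathbf S&=a\mathbf A+v\Psi-\nu\mathbf W.\end{aligned}\tag{B.3}$$
Here $\Phi$ is an odd function of $(\Theta,\xi)$ of norm one, orthogonal to $\Theta$ and $\xi$. The operator $\Psi$ has norm one in $L^2$ and is orthogonal to $1,\mathbf A,\mathbf W$.

Within the real Hermitian part of $\mathcal H$, let $\mathcal S$ be the closed span of $\mathsf c$ and the series networks. Let $\mathcal P$ be the orthogonal complement of $\theta$ in the closed span of $\mathsf e$ and the parallel networks. The spaces $\mathbb R\theta$, $\mathcal S$ and $\mathcal P$ are orthogonal.

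A unit vector $\zeta\in\mathcal S$ lies in $\mathcal H_2$ and is orthogonal to $\mathsf e$. So it is a standard normal variable independent of $\theta$. Let $\Phi(\zeta)$ be $\Phi$ evaluated at $(\theta,\zeta)$. This vector is real and Hermitian, lies in the symmetric Fock space over $\{\mathsf e,\zeta\}$, and is orthogonal to $\mathbf j,\theta,\zeta$. Wick products of two or more factors lie in the span of the parallel networks. Hence $\Phi(\zeta)$ is a unit vector of $\mathcal P$.

For a unit vector $w\in\mathcal P$, the operator $L_w$ is standard semicircular and free from $(\mathbf A,\mathbf P)$. Let $\Psi(w)$ be $\Psi$ evaluated with $\mathbf W=L_w$. This vector is real and Hermitian, lies in the full Fock space over $\{\theta,\mathsf c,w\}$, and is orthogonal to $\mathbf 1,\theta,w$. Words of length two or more lie in the span of the series networks. Hence $\Psi(w)$ is a unit vector of $\mathcal S$.

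Evaluate the first line of (B.3) at $\zeta$ and at $\zeta'$. The subdifferential of $|\cdot|$ is monotone, so $\mathbb E(u-u')(\omega-\omega')\ge0$. By orthogonality of $\mathcal S$ and $\mathcal P$, this reads
$$\nu y\,\|\Phi(\zeta)-\Phi(\zeta')\|^2\le vx\,\|\zeta-\zeta'\|^2.$$
Let $[m_-,m_+]\subset(0,\infty)$ contain the spectrum of $\mathbf\Omega$, and evaluate the second line at $w$ and at $w'$. We have $\tau[(\mathbf\Omega^{-1}-\mathbf\Omega'^{-1})(\mathbf\Omega-\mathbf\Omega')]\le-m_+^{-2}\|\mathbf\Omega-\mathbf\Omega'\|^2$, and therefore
$$(vx+m_+^{-2}x^2)\,\|\Psi(w)-\Psi(w')\|^2\le\nu y\,\|w-w'\|^2.$$
Thus $\Psi\circ\Phi$ is a strict contraction of the unit sphere of $\mathcal S$. Let $\zeta$ be its fixed point and $w=\Phi(\zeta)$. For
$$\omega^*=t\theta+x\zeta+yw,\qquad u^*=a\theta+v\zeta-\nu w,$$
the two lines of (B.3) give (i) and (ii). ∎

### B.3 Proof of Theorem 2.1

*Step 1: a strongly convex surrogate.* Let $S$ be obtained from $\hat\Sigma_n$ by clipping the eigenvalues of $Z^\top Z/n$ at $(2+\sqrt\gamma)^2$. Then $\|S\|_2\le C$, and $S=\hat\Sigma_n$ with probability tending to one by (F3). Theorem 3.1 gives $A_n\rightsquigarrow\theta$, $\Sigma_n\rightsquigarrow\mathbf\Sigma$ and $S\rightsquigarrow\mathbf S$.

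Let $\psi$ be a $C^1$ function on $\mathbb R$ that equals $-\log$ on $[m_-,m_+]$ and has second derivative $m_-^{-2}$ to the left and $m_+^{-2}$ to the right of this interval. Let $\tilde\Omega$ minimize
$$\operatorname{tr}(S\Omega)+\operatorname{tr}\psi(\Omega)+\lambda p^{-1/2}|\Omega|_1$$
over symmetric $\Omega$, and put $\tilde U=-S-\psi'(\tilde\Omega)$. This pair satisfies the last two conditions in (1.2). By strong convexity and (F1), it is a Lipschitz function of $S$ in Frobenius norm, with a constant independent of $n$.

Choose a real symmetric $H\rightsquigarrow\omega^*+u^*$ with zero diagonal. Let $E$ be its entrywise soft thresholding at level $\lambda/\sqrt p$. By Lemma B.2(i) and Theorem 3.1(d), $E\rightsquigarrow\omega^*$ and $H-E\rightsquigarrow u^*$. The matrix $dI+E$ solves the surrogate problem exactly for the input $-(H-E)-\psi'(dI+E)$. By Lemma B.2(ii) and Theorem 3.1(b), this input has symbol $\mathbf S$. The Lipschitz property therefore gives
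$$\tilde\Omega\rightsquigarrow d+\omega^*,\qquad\tilde U\rightsquigarrow u^*.\tag{B.4}$$
Let $\bar\Omega$ be $\tilde\Omega$ with its eigenvalues clipped to $[m_-,m_+]$, and put
$$R=\bar\Omega^{-1}-S-\tilde U=\bar\Omega^{-1}+\psi'(\tilde\Omega).$$
Both $R$ and $\bar\Omega-\tilde\Omega$ are Lipschitz functions of $\tilde\Omega$ that vanish on $[m_-,m_+]$. Hence $[\![R]\!]=[\![\bar\Omega-\tilde\Omega]\!]=0$.

*Step 2: smoothing the innovations.* By symmetry, we may write the entries of $Z$ as an odd function of independent standard normal variables. Fix a small $\varepsilon>0$. Approximate this function within $\varepsilon$ in $L^2$ by an odd Lipschitz function of variance one. Mark with a prime the objects of Step 1 built from the resulting matrix $Z'$.

Step 1 applies to the primed objects. The matrices $S',\tilde\Omega',\tilde U',R'$ are regular, because clipping singular values is Lipschitz and all the maps involved commute with conjugation by signed permutations. By (F3), with probability tending to one,
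$$\|S-S'\|_2\le C\varepsilon,\qquad\|\tilde\Omega-\tilde\Omega'\|_F+\|\tilde U-\tilde U'\|_F+\|\bar\Omega-\bar\Omega'\|_F\le C\varepsilon\sqrt p.\tag{B.5}$$
Here and below, $C$ does not depend on $\varepsilon$.

*Step 3: convergence in trace norm.* Work on the event $S=\hat\Sigma_n$. Up to a constant, the objective in (1.1) equals
$$\mathcal D(\Omega)+\mathcal B(\Omega)-\operatorname{tr}[(R'+S'-S)\Omega],$$
where
$$\mathcal D(\Omega)=\operatorname{tr}(\bar\Omega'^{-1}\Omega)-\log\det(\bar\Omega'^{-1}\Omega)-p\ge0,\qquad\mathcal B(\Omega)=\lambda p^{-1/2}|\Omega|_1-\operatorname{tr}(\tilde U'\Omega)\ge0.$$
We have $\mathcal D(\bar\Omega')=0$. Since $\mathcal B(\tilde\Omega')=0$, also $\mathcal B(\bar\Omega')=o_{\mathbb P}(p)$.

Pairing (1.2) with $\hat\Omega$ gives $|\hat\Omega|_1\le p^{3/2}/\lambda$. Lemma 5.1 then shows that $|\operatorname{tr}(R'\hat\Omega)|=o_{\mathbb P}(1)(p+\operatorname{tr}\hat\Omega)$. Comparing the objective at $\hat\Omega$ and at $\bar\Omega'$, we obtain
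$$\mathcal D(\hat\Omega)+\mathcal B(\hat\Omega)\le(C\varepsilon+o_{\mathbb P}(1))(p+\operatorname{tr}\hat\Omega).$$
The inequality $x-1-\log x\ge x/2-1$ gives $\operatorname{tr}\hat\Omega\le2m_+(p+\mathcal D(\hat\Omega))$. For small $\varepsilon$, it follows that
$$\mathcal D(\hat\Omega)+\mathcal B(\hat\Omega)\le(C\varepsilon+o_{\mathbb P}(1))\,p.\tag{B.6}$$

Let $x_k$ be the eigenvalues of $\bar\Omega'^{-1/2}\hat\Omega\bar\Omega'^{-1/2}$, so that $\mathcal D(\hat\Omega)=\sum_k(x_k-1-\log x_k)$. By (1.2), $\|\hat\Omega^{-1}\|_F\le C\sqrt p$, so $\sum_kx_k^{-2}\le Cp$. For every $\delta>0$ there is $C_\delta$ such that, for all $x>0$,
$$|x-1|+|x^{-1}-1|+|\log x|\le\delta(1+x^{-2})+C_\delta(x-1-\log x).$$
Sum this over $k$, and use (B.5), (B.6) and $\hat U-\tilde U=\hat\Omega^{-1}-\bar\Omega^{-1}+R$. Letting $\varepsilon\to0$ and then $\delta\to0$ gives
$$\|\hat\Omega-\tilde\Omega\|_1+\|\hat U-\tilde U\|_1+|\log\det\hat\Omega-\log\det\bar\Omega|=o_{\mathbb P}(p).\tag{B.7}$$

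By (B.4), Lemma B.2(ii) and Theorem 3.1, part (b) holds with $\tilde\Omega$ in place of $\hat\Omega$ for $f(x)=x$ and for $f(x)=(x-z)^{-1}$, $z\notin\mathbb R$. The log-determinant statement holds for $\bar\Omega$. The bound (B.7) and the resolvent identity transfer these statements to $\hat\Omega$. Convergence of the Stieltjes transforms of the positive spectral measures weighted by $B_n$ proves (b).

*Step 4: entrywise convergence.* Put $w_{ij}=\lambda-\sqrt p\,|\tilde U'_{ij}|\in[0,\lambda]$ for $i\neq j$. Then $w_{ij}\tilde\Omega'_{ij}=0$ and $\sum_{i\neq j}w_{ij}|\hat\Omega_{ij}|\le\sqrt p\,\mathcal B(\hat\Omega)$. By (B.5) and (B.6),
$$\sum_{i\ne j}w_{ij}|\hat\Omega_{ij}-\tilde\Omega_{ij}|\le(C\varepsilon+o_{\mathbb P}(1))\,p^{3/2}.$$
Moreover, $\bar w\to\mathbb E(\lambda-|u|)>0$, a limit that does not depend on $\varepsilon$. Apply Lemma 5.2 with $\Delta=\hat\Omega-\tilde\Omega$, use (B.7), and let $\varepsilon\to0$. This gives $|\hat\Omega-\tilde\Omega|_1=o_{\mathbb P}(p^{3/2})$.

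Next take $w_{ij}=\min(1,\sqrt p\,|\tilde\Omega'_{ij}|)$, for which $\bar w\to\mathbb E\min(1,|\omega|)>0$. If $\tilde\Omega'_{ij}\ne0$ and $\hat U_{ij}\ne\tilde U'_{ij}$, then $\hat\Omega_{ij}\tilde\Omega'_{ij}\le0$. Hence
$$w_{ij}|\hat U_{ij}-\tilde U'_{ij}|\le2\lambda|\hat\Omega_{ij}-\tilde\Omega'_{ij}|.$$
The same argument with $\Delta=\hat U-\tilde U$ gives $|\hat U-\tilde U|_1=o_{\mathbb P}(p^{3/2})$. Part (a) now follows from (B.4), Lemma B.2(i) and Theorem 3.1(d).

*Step 5: uniqueness.* Steps 1 to 4 apply to every solution of (2.3). So all solutions have the same $d=\tau(\mathbf\Omega)$ and the same law of $(\Theta,\omega,u)$. The density of $u$ at $\lambda-$ is $\kappa$ times the density of $\omega$ at $0+$, and both are positive. This determines $\kappa$, and then $h=\omega+\kappa u$ determines $\alpha$ and $\sigma$. Existence is Lemma B.1. ∎

## C Proofs of the results in Section 3

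### C.1 Products of two graph matrices

**Lemma C.1.** *(a) Let $F$ be non-series, and let $G=G_1\cdot G'$ with $G_1$ non-series, where $G'=\mathbf 1$ is allowed. Then*
$$M_FM_G\rightsquigarrow F\cdot G+\langle F^\top,G_1\rangle\,G'+\sqrt\gamma\,\mathbb 1\{F=G_1=\mathsf c\}\,G.$$

*(b) Let $F,G_1,\dots,G_m$ be non-parallel and $G=G_1\parallel\dots\parallel G_m$, the empty product being $\mathbf j$. With $\odot$ denoting the entrywise product,*
$$\sqrt p\,M_F\odot M_G\rightsquigarrow F\parallel G+\sum_l\langle F,G_l\rangle\,\big(\parallel_{l'\ne l}G_{l'}\big).$$

*Proof.* Expand an entry of the product according to which vertices of $F$ receive the same label as which vertices of $G$. Let $r$ be the number of such coincidences beyond those the product prescribes. On pairs of labels used by both factors, expand products of Hermite polynomials into Hermite polynomials, and write $Z_{ka}^2=1+(Z_{ka}^2-1)$.

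This gives finitely many terms. Each is a sum, over injective labellings of $N$ vertices, of a product of independent centered variables of bounded variance. Let $J$ be the set of summed vertices that are left with no nonconstant factor. Two labellings are uncorrelated unless they use the same labels outside $J$. The sum therefore has $L^2$ norm $O(p^{(N+|J|)/2})$. With the normalization in (3.1), in both (a) and (b) the term has $L^2$ norm
$$O\big(p^{-1/2}\,p^{(|J|-r)/2}\big).\tag{C.1}$$
Off-diagonal terms with $|J|<r$ are thus negligible, and so are diagonal terms with $|J|\le r$.

Let $T$ be the set of vertices shared by the two factors. Then $J\subset T$. At a vertex of $J$, the edges of $F$ and of $G$ coincide, with multiplicities, so all its neighbours lie in $T$. We also use that every inner vertex of a network lies on a simple path between the terminals, which follows by induction.

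(a) Let $k$ be the summation index of the matrix product, so that $k\in T$. First let $i\ne j$. Then $|T|=r+1$. If $J$ is empty, only $r=0$ contributes, and this gives $M_{F\cdot G}$.

Suppose that $J$ is nonempty and $|J|\ge r$. Since $F$ is connected and $i\notin J$, the set $T\setminus J$ consists of exactly one vertex $w$. If $w=k$, a vertex of $J$ could not be joined to $i$ in $F$ without passing through $k$, which is impossible. So $k\in J$. It follows that, in each of $F$ and $G$, the vertex $w$ is the other terminal or separates the terminals. The set $J$ consists of the vertices on the side of $k$, and the two parts between $k$ and $w$ are identified isomorphically.

Since $F$ is non-series, there are only two cases.

- If $w=i$, then $F^\top$ is identified with $G_1$. Summing over the labels in $J$ gives $(1+o(1))\langle F^\top,G_1\rangle M_{G'}$.
- Otherwise $F=\mathsf c$ and $w$ is its sample vertex. Then $G_1=\mathsf c$, and summing over $k$ gives $(1+o(1))\sqrt{p/n}\,M_G$.

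Now let $i=j$. By (C.1), a term contributes only if $k$ and all $r$ matched vertices lie in $J$. This identifies $F^\top$ with all of $G$, and gives $(1+o(1))\langle F^\top,G\rangle I$. This is the second term of the formula when $G'=\mathbf 1$, and it vanishes otherwise.

(b) For $F=\mathsf e$, the formula is the recursion $x\mathrm{He}_m=\mathrm{He}_{m+1}+m\mathrm{He}_{m-1}$. Otherwise $F$ has a connected interior and no edge between its terminals. A term contributes only if all $r$ matched inner vertices lie in $J$. They then form a union of components of the interior, both of $F$ and of $G$. Either $r=0$, which gives $M_{F\parallel G}$, or $F$ is identified isomorphically with some $G_l$, which gives the $l$-th summand. ∎

By (a), left multiplication by $M_\eta$ acts on finite combinations as $L_\eta$, for every finite Hermitian combination $\eta\in\mathcal H_1$. By (b), entrywise multiplication by $\sqrt p\,M_\eta$ acts as multiplication by the Gaussian variable $\eta$, for every finite real combination $\eta\in\mathcal H_2$. Both limit operators are essentially self-adjoint on finite combinations. The first is bounded, and for the second all polynomials are analytic vectors.

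### C.2 Passing to resolvents

**Lemma C.2.** *Let $T_n$ be one of these multiplication operators and $T$ its limit. If $f$ is bounded and continuous and $B_n\rightsquigarrow b$ in the corresponding Fock space, then $f(T_n)B_n\rightsquigarrow f(T)b$.*

*Proof.* The operator $T_n$ is self-adjoint for the Frobenius inner product, so $\|(T_n-z)^{-1}\|\le1/|\operatorname{Im}z|$. Let $b=(T-z)b'$ with $b'$ a finite combination. Then
$$[\![(T_n-z)^{-1}B_n-M_{b'}]\!]\le|\operatorname{Im}z|^{-1}\,[\![B_n-(T_n-z)M_{b'}]\!]=0.$$
Such $b$ are dense, so the claim holds for resolvents. By the Stone–Weierstrass theorem, it holds for $f\in C_0(\mathbb R)$. For general $f$, write $f=f\chi+f(1-\chi)$ with a compactly supported cutoff $\chi$. The contribution of the second term is at most $\sup|f|\,\|(1-\chi)(T)b\|$, which tends to zero as $\chi\uparrow1$. ∎

### C.3 Proof of Theorem 3.1

Part (a) holds because the off-diagonal part of $Z^\top Z/n$ is $\sqrt{\gamma_n}M_{\mathsf c}$, while its diagonal differs from $I$ by $O(1)$ in mean squared Frobenius norm.

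For the limits of traces and averages, it suffices to consider a single network $F$. We have $\operatorname{tr}M_F=0$. The count leading to (C.1) shows that the average entry of $\sqrt p\,M_F$ is $O(1/p)$ in $L^2$.

Let $\mathcal A$ be the unital algebra generated by the $L_\eta$, with $\eta$ a finite combination. It is dense in $L^2(\mathcal M)$. In a polynomial $\mathbf X\in\mathcal A$, replace each $L_\eta$ by $M_\eta$ with its eigenvalues clipped to the interval between $\pm\|L_\eta\|$. By Lemma C.2, the resulting matrices $X_n'$ are uniformly bounded, and $X_n'B_n\rightsquigarrow\mathbf Xb$ whenever $B_n\rightsquigarrow b$. The construction respects adjoints, so Hermitian symbols are exactly the self-adjoint elements.

For self-adjoint $\mathbf X\in\mathcal A$, uniform polynomial approximation gives $f(X'_n)\rightsquigarrow f(\mathbf X)$. Approximating $b$ by such $\mathbf X$ and using (F1) on both sides proves (b). For (c), first approximate $b$ by an element of $\mathcal A$, using the bounds on $Y_n$ and $\mathbf Y$. Then approximate $\mathbf Y$ in $L^2$ by an element of $\mathcal A$.

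For (d), use instead the algebra generated by $\cos\eta$ and $\sin\eta$, with $\eta\in\mathcal H_2$ a finite real combination. It is dense in the Gaussian $L^2$ space. By Lemma C.2, applied starting from $M_{\mathbf j}$, each of its elements is the symbol of a matrix with entries $O(p^{-1/2})$, and products correspond to rescaled entrywise products. Uniform polynomial approximation of $\varphi$ proves (d) when the $b_l$ belong to this algebra. The Lipschitz property of $\varphi$ extends it to all $b_l$. ∎

## D Proofs of the results in Section 4

### D.1 Proof of Proposition 4.1

The limit of the loss follows from Theorem 2.1(b) and $\Sigma_n\rightsquigarrow\mathbf\Sigma$. By (1.2), $\hat\Omega_{ij}\ne0$ exactly when $\sqrt p\,|\hat\Omega_{ij}+\kappa\hat U_{ij}|>\kappa\lambda$. Since $h$ has no atoms, Theorem 2.1(a) gives $\hat c\to c$. The indicator of $\{\Theta=0\}$ can be approximated by Lipschitz functions in $L^1$, both in the limit and, by the law of large numbers, empirically. This gives the two selection rates. ∎

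### D.2 Proof of Proposition 4.2

Write $f^{[1]}(x,x')$ for the divided difference of $f$. If $o=\phi_\beta(x)$ and $o'=\phi_\beta(x')$, then
$$\phi_\beta^{[1]}(x,x')=-\frac{oo'}{1+\beta oo'}.$$
Free integration by parts in the semicircular element $\mathbf W$ gives
$$y=\tau(\mathbf W\phi_\beta(\mathbf M))=\frac y{c\kappa}\iint\frac{oo'}{1+\beta oo'}\,\mu(do)\,\mu(do'),$$
where $\mu$ is the law of $\mathbf\Omega$. Since $y>0$ and $\beta c\kappa=1-c$, this says that $\iint(1+\beta oo')^{-1}d\mu\,d\mu=c$. The left side is strictly decreasing in $\beta$. Theorem 2.1(b) and $\hat c\to c$ therefore imply $\hat\beta\to\beta$, and so $\hat\kappa\to\kappa$. The last claim follows from Theorem 2.1(a), as $\omega+\kappa u=h$. ∎

### D.3 Proof of Proposition 4.3

Let $\rho_n$ and $\rho_n'$ be $n/p$ times the spectral measures of $D$ and of $D-rr^\top$ in the vector $r$. Let $\rho$ and $\rho'$ be the spectral measures of $\mathbf M$ weighted by $\mathbf S$ and by $\mathbf\Sigma$. Denote their Stieltjes transforms by $m_n,m_n',m,m'$. We have
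$$m_n'-m_n=\gamma_nm_nm_n',\qquad m'-m=\gamma mm'.\tag{D.1}$$
The first identity is the Sherman–Morrison formula.

For the second, realize $\mathbf M$ as the limit of a Gaussian sample covariance matrix $\hat\Sigma$ plus a bounded matrix that is independent of the innovations. Let $G$ be the resolvent of this sum, and $G_{-k}$ the resolvent with $x_k$ left out. Then
$$p^{-1}\operatorname{tr}(\hat\Sigma G)=p^{-1}\sum_k\frac{b_k}{1+b_k},\qquad b_k=n^{-1}x_k^\top G_{-k}x_k\to\gamma m'.$$
Hence $m=m'/(1+\gamma m')$, which is the second identity.

Now $m_n(z)=p^{-1}\operatorname{tr}[\hat\Sigma_n(\hat\Omega^{-1}-\hat\beta\hat\Omega-z)^{-1}]$ tends to $m(z)$, by Theorem 2.1(b) and Proposition 4.2. By (D.1), $m_n'\to m'$. The total masses also converge, since $\tau(\mathbf S)=\tau(\mathbf\Sigma)$. So $\rho_n\to\rho$ and $\rho_n'\to\rho'$ weakly.

The identities (D.1) extend from resolvents to all $f\in C^1$ in the form
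$$\int f\,d\rho_n'=\int f\,d\rho_n-\gamma_n\iint f^{[1]}\,d\rho_n\,d\rho_n',$$
and likewise for the limits. Take $f=\phi_{\hat\beta}$. The first term on the right is $p^{-1}\operatorname{tr}(\hat\Sigma_n\hat\Omega)$, which tends to $\tau(\mathbf S\mathbf\Omega)$. In the second term, $f^{[1]}$ is bounded by $1/\hat\beta$ and is continuous in its arguments and in $\hat\beta$. Therefore
$$\frac np\,r^\top\phi_{\hat\beta}(D-rr^\top)r\longrightarrow\int\phi_\beta\,d\rho'=\tau(\mathbf\Sigma\mathbf\Omega).$$
By Theorem 2.1(b), $p^{-1}\operatorname{tr}(\Sigma_n\hat\Omega)$ has the same limit. ∎

## E Proofs of the results in Section 5

### E.1 Proof of Lemma 5.1

Choose $\delta_0\to0$ with $\delta_0\ge p^{-1/4}$ and $\mathbb E\|R\|_F^2\le\delta_0^2p$. Put
$$\delta_l=\max(2^{-l}\delta_0,\,p^{-1/4}),\qquad\epsilon_l=\delta_l^{1/4},\qquad N=\lceil\log_2p\rceil.$$
Then $\sum_{l<N}\epsilon_l\to0$.

Start with $R_0=R$. Obtain $Y_l$ from $R_l$ by soft thresholding all entries at level $\epsilon_l/\sqrt p$. Obtain $R_{l+1}$ from $Y_l$ by soft thresholding the eigenvalues at level $\epsilon_l$. Both maps are 1-Lipschitz, fix $0$, and commute with conjugation by signed permutations. So $R_l$, $Y_l$ and $|Y_l|=(Y_l^2)^{1/2}$ are regular with the same constant $L$. We claim that, for large $n$,
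$$\mathbb E\|R_l\|_F^2\le4^{-l}\delta_0^2p\qquad(l\le N).\tag{E.1}$$

Assume (E.1) for some $l<N$. By permutation invariance, each column of $R_l$ has mean squared norm at most $\delta_l^2$. By (F4), outside an event of probability $Ce^{-\sqrt p/C}$, all columns have norm at most $2\delta_l$. Each column of $Y_l$ then has at most $k=\lceil4\delta_l^{3/2}p\rceil$ nonzero entries.

By invariance, $\mathbb E|Y_l|=bI$ for a scalar $b\le\delta_l$. Apply (F4) on a $1/4$-net of the $k$-sparse unit vectors, which has at most $\binom pk9^k$ points. Outside an event of probability $e^{-k}\le e^{-\sqrt p}$, every $k$-sparse unit vector $a$ satisfies
$$a^\top|Y_l|\,a\le\delta_l+CL\sqrt{(k/p)\log(ep/k)}\le C\delta_l^{1/2}.$$
We apply this bound to the columns of $Y_l$ itself. Since $\operatorname{st}(x;\epsilon)^2\le|x|^3/\epsilon$,
$$\|R_{l+1}\|_F^2\le\frac{\operatorname{tr}|Y_l|^3}{\epsilon_l}=\frac1{\epsilon_l}\sum_j(Y_le_j)^\top|Y_l|\,(Y_le_j)\le C\delta_l^{1/4}\|Y_l\|_F^2\le\tfrac18\|R_l\|_F^2.$$
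On the exceptional events we use $\|R_{l+1}\|_F\le\|R\|_F$ and $\mathbb E\|R\|_F^4\le Cp^2$. They contribute at most $Cpe^{-\sqrt p/C}$ to the expectation. This proves (E.1) for $l+1$.

Now put
$$R^{(2)}=\sum_{l<N}(R_l-Y_l),\qquad R^{(1)}=R_N+\sum_{l<N}(Y_l-R_{l+1}).$$
Then $\sqrt p\max_{i,j}|R^{(2)}_{ij}|\le\sum_l\epsilon_l$ and $\|R^{(1)}\|_2\le\|R_N\|_F+\sum_l\epsilon_l$. Both tend to zero, by (E.1). ∎

### E.2 Proof of Lemma 5.2

By permutation invariance, the vector $(\bar w-w_{ij})_{i<j}$ is centered. It is an $O(1)$-Lipschitz function of a standard Gaussian vector. Let $G_{ij}$ be independent standard normal variables. By (F4) and the Sudakov–Fernique inequality,
$$\mathbb E\sup_{\|\Delta\|_1\le1}\sum_{i<j}(\bar w-w_{ij})|\Delta_{ij}|\le C\,\mathbb E\sup_{\|\Delta\|_1\le1}\sum_{i<j}G_{ij}|\Delta_{ij}|\le C\,\mathbb E\sup_{\|\Delta\|_1\le1}\sum_{i<j}G_{ij}\Delta_{ij}\le C\sqrt p.$$
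The last step is the operator norm bound for a Gaussian Wigner matrix. The supremum on the left is nonnegative, so Markov's inequality completes the proof. ∎
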